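\documentclass[12pt]{article}
\usepackage{amssymb}
\begin{document}
\title{Stacks of mice and the tree property\\ at $\aleph_2$ and $\aleph_3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that $2^{\aleph_0}=\aleph_2$ and that neither $\aleph_2$ nor
$\aleph_3$ carries an Aronszajn tree. We prove that some inner model has a
proper class of Woodin cardinals and a proper class of strong cardinals, and
that $ZF+AD_{\mathbb R}$ is consistent. The main step is a weak covering
argument for a stack of mice over $K^c|\nu$, where $\nu$ is a suitable
ordinal between $\aleph_2$ and $\aleph_3$.
\end{abstract}

Call a premouse {\it non-domestic} if it has an active initial segment whose
critical point $\kappa$ is, in that segment, a limit of Woodin cardinals and
of $<\kappa$-strong cardinals (cf.\ \cite{ANS}). Schindler \cite{WCTP} proved
that below a strong cardinal the core model computes the successor of each
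cardinal with the tree property, so that two consecutive cardinals cannot
both have it. He anticipated extensions to far larger core models. Jensen,
Schimmerling, Schindler and Steel \cite{JSSS} later obtained a non-domestic
premouse from the failure of $\square(\delta)$ and $\square_\delta$, for
regular $\delta\geq\aleph_3$ such that $\mu^{\aleph_0}<\delta$ for all
$\mu<\delta$. Their hypothesis excludes the basic case of the pair
$\aleph_2,\aleph_3$. We shall prove a result which covers it.

\bigskip
{\sc Theorem.} {\it Let $\delta\geq\aleph_2$ be regular with
$\delta^{\aleph_0}=\delta$, and suppose that $\square(\delta)$ and
$\square^\star_\delta$ both fail. Then the certified $K^c$ construction
reaches a non-domestic premouse. Hence there is an inner model with a proper
class of Woodin cardinals and a proper class of strong cardinals, and
$ZF+AD_{\mathbb R}$ is consistent.

In particular, these conclusions hold if $2^{\aleph_0}=\aleph_2$ and both
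$\aleph_2$ and $\aleph_3$ have the tree property.}

\bigskip
The last sentence follows from the rest, since $\square(\delta)$ yields an
Aronszajn tree on $\delta$ (cf.\ \cite{Tod}), and the weak square principle
$\square^\star_\delta$ yields a special one on $\delta^+$ (cf.\ \cite{fine}).

Abraham \cite{Abr} forced the tree property at $\aleph_2$ and $\aleph_3$,
with $2^{\aleph_0}=\aleph_2$, from a supercompact cardinal and a weakly
compact cardinal above it. Lower bounds for the tree property at consecutive
cardinals were studied by Foreman, Magidor and Schindler \cite{FMS}.
Schimmerling \cite{threads} derived projective determinacy from the failure
of $\square(\delta)$ and $\square_\delta$ for regular
$\delta\geq\aleph_2\cdot 2^{\aleph_0}$, and Steel extended this line of
argument to $AD^{L({\mathbb R})}$ (cf.\ the introductions of \cite{JSSS} and
\cite{Pmax}). To our knowledge $AD^{L({\mathbb R})}$ has remained the best
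lower bound for Abraham's configuration. Trang \cite{Trang} reaches
$AD_{\mathbb R}$ at these cardinals from a different theory, namely
$MM({\mathfrak c})+\lnot\square(\omega_3)$ together with a further
hypothesis. For recent upper bounds on failures of square, see \cite{BLS}.

We do not know whether $\delta^{\aleph_0}=\delta$ can be omitted from the
Theorem, and the exact strength of the tree property at $\aleph_2$ and
$\aleph_3$ remains open.

The stack of mice and the lifting argument below come from \cite{JSSS}, the
background condition from \cite{MiSch}, and the use of threads from
\cite{threads}. The covering argument of \cite{JSSS} needs countably closed
hulls which are smaller than the cardinal over which mice are stacked, and at
$\aleph_2=2^{\aleph_0}$ there are none. The new idea is to stack mice over a
{\it singular} ordinal $\nu$ between $\delta$ and $\delta^+$. The failure of
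$\square^\star_\delta$ lets us choose $\nu$ so that it behaves like a
countably closed regular cardinal with respect to any countably many sets
from the stack, and this suffices to certify extenders.

\bigskip
We begin with the choice of $\nu$. Fix $\delta$ as in the Theorem, put
$\lambda=\delta^+$, and let $\chi$ be a large regular cardinal. A {\it tower}
is a continuous increasing sequence $(X_\alpha:\alpha<\lambda)$ of elementary
submodels of $H_\chi$ of size $\delta$ such that $\delta+1\subset X_0$,
${}^\omega X_{\alpha+1}\subset X_{\alpha+1}$, and
$(X_\beta:\beta\leq\alpha)\in X_{\alpha+1}$. As $\delta^{\aleph_0}=\delta$,
any element of $H_\chi$ lies in $X_0$ for some tower. Elements of $X_\alpha$
of size $\leq\delta$ are subsets of $X_\alpha$, and $X_\alpha$ is countably
closed if $cf(\alpha)>\omega$. We write $\Gamma$ for the club of all
$\alpha$ with $X_\alpha\cap\lambda=\alpha$.

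\bigskip
{\sc Lemma 1.1.} {\it For every tower there is a limit point $\nu$ of
$\Gamma$ such that $cf(\nu)=\delta$ and}
\begin{itemize}
\item[$(*)$] {\it if $a\subset\nu$ has order type $<\nu$, and
$a\cap\alpha\in X_{\alpha+1}$ for all sufficiently large $\alpha<\nu$, then
$a$ is bounded in $\nu$.}
\end{itemize}

{\it Proof.} Assume otherwise. For each limit $\nu<\lambda$ we find a club
$C_\nu\subset\nu$ of order type $\leq\delta$, in such a way that
$\{C_\nu\cap\alpha:\nu\geq\alpha\}$ has size $\leq\delta$ for every $\alpha$.
This gives $\square^\star_\delta$, a contradiction.

If $\nu$ is not a limit point of $\Gamma$, choose $C_\nu$ above
$\sup(\Gamma\cap\nu)$. Such a $\nu>\alpha$ has $C_\nu\cap\alpha=\emptyset$
unless $\nu\leq\min(\Gamma\setminus\alpha)$. For limit points $\nu$ of
$\Gamma$ we arrange that $C_\nu\cap\alpha\in X_{\alpha+1}$ for all
$\alpha<\nu$.

If $cf(\nu)=\delta$, let $a$ be a counterexample to $(*)$. We may assume that
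$a$ is closed in $\nu$. Let $(a_i:i<\gamma)$ enumerate $a$, and let
$d\in X_{\gamma+1}$ be a club in $\gamma$ of order type $\delta$. A tail of
$\{a_i:i\in d\}$ serves as $C_\nu$.

If $cf(\nu)\leq\omega_1$, any club of order type $cf(\nu)$ works, by the
countable closure of $X_{\alpha+1}$. This finishes the proof when
$\delta=\aleph_2$. In general we use Shelah's theorem \cite{Sh} that the
limit ordinals $\nu<\lambda$ of cofinality $<\delta$ are covered by sets
$T_i$, $i<\delta$, carrying partial squares. That is, there are clubs
$C^i_\nu\subset\nu$ of order type $<\delta$, for $\nu\in T_i$, such that
$C^i_\nu$ and $C^i_{\nu'}$ agree below each common limit point. Take such a
system in $X_0$, and let $C_\nu$ be some $C^i_\nu$. Up to a finite set,
$C_\nu\cap\alpha$ is determined by $i$ and an ordinal $\leq\alpha$.

\hfill $\square$ (Lemma 1.1)

\bigskip
We next collect the inner model theory to be used. Premice are those of
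\cite{FSIT} and \cite{outline}. We write $o(N)$ for the height of $N$,
$N|\alpha$ for its initial segment of height $\alpha$, $N\|\alpha$ for the
passive version of that segment, and $\lhd$ for ``proper initial segment''.
If $\theta$ is the largest cardinal of $N$, then $\theta^{+N}$ means $o(N)$.
The $n$th reduct of $N$ is an amenable structure of height $\rho_n(N)$ whose
$\Sigma_1$ hulls are the traces of the hulls $Hull^N_{n+1}$. For $n=0$ it is
the amenable code of $N$, squashed if $N$ is of type III.

An $n$-sound premouse is an {\it $n$-mouse} if its countable elementary
substructures are $\omega_1+1$ iterable at degree $n$, for countable stacks
of normal trees. A {\it mouse} is a $0$-mouse. We call $N$ a {\it collapsing
mouse at $\nu$} if $\nu$ is a cardinal of $N$ and, for some $n$, $N$ is an
$n$-mouse with
$$\rho_{n+1}(N)\leq\nu\leq\rho_n(N)\quad\mbox{and}\quad
N=Hull^N_{n+1}(\nu\cup p_{n+1}(N)).$$

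We use the background condition of \cite{MiSch} in the following form. A
$\Sigma_{1+}$ formula is one of the shape
$\exists u\exists v\,({}^\omega u\subset u\wedge\varphi)$ with $\varphi$
being $\Sigma_0$. Given an extender sequence $E$ and $s\colon\omega\to On$,
let $tp(s)$ be the set of $\Sigma_{1+}$ formulae true of $s$ and
$E\upharpoonright\sup ran(s)$. Let $tp_\kappa(s)$ be the same set computed in
$V_\kappa$. Types are thus essentially reals. A $(\kappa,\xi)$-extender $F$
is {\it certified} (relative to $E$) if for every $s\colon\omega\to\xi$ and
every countable family ${\cal A}$ of sets measured by $F$ there is
$\bar s\colon\omega\to\kappa$ such that
\begin{itemize}
\item $tp_\kappa(\bar s)=tp(s)$, and
\item $\bar s''u\in x$ whenever $u\subset\omega$ is finite and
$x\in{\cal A}\cap F_{s''u}$.
\end{itemize}
Certified extenders are countably complete. The {\it certified $K^c$
construction} $(N_\xi)$ adds a top extender whenever this produces a premouse
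and the extender, restricted to its natural length, is certified relative to
the current sequence.

Facts A and B assume that no $N_\xi$ with $\xi<\lambda$ is non-domestic.

\bigskip
{\sc Fact A} (\cite{ANS}, \cite{MiSch}; cf.\ \cite{JSSS} \S 2). {\it The
construction does not break down before $\lambda$. The premouse $W=N_\lambda$
has height $\lambda$. Each of its proper initial segments is the core of some
$N_\xi$, is domestic, and is an $n$-mouse for all $n$.}

\bigskip
{\sc Fact B} (\cite{FSIT} \S 11, \cite{CMIP} \S 1; cf.\ \cite{MiSch} and
\cite{JSSS} \S 3). {\it Let $\mu<\nu<\lambda$ be limit cardinals of $W$. Let
$G$ be a $(\mu,\nu)$-extender over $W$, certified relative to the sequence of
$W$, such that $i_G(W|\mu)|\nu=W|\nu$. Then $G\upharpoonright\xi\in W$ for
all $\xi<\nu$. Indeed, the proper initial segments of $G$ are on the sequence
of $W$, or one ultrapower away from it, as the initial segment condition
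requires.}

\bigskip
This is the usual maximality of $K^c$. Its proof is an induction on the proper
initial segments of $G$, each of which is certified because $G$ is.

\bigskip
{\sc Fact C} (condensation; \cite{FSIT} \S 8, \cite{outline} \S 5,
\cite{JSSS} \S 1). {\it Let $Q$ be a sound $n$-mouse with
$\rho_{n+1}(Q)=\rho_\omega(Q)$. If $\bar Q\to Q$ is elementary with critical
point $\rho_\omega(\bar Q)$, and this ordinal is a cardinal of $Q$, then
$\bar Q\lhd Q$.}

\bigskip
{\sc Fact D} (\cite{SZ}, \cite{threads}; cf.\ \cite{JSSS}). {\it Let $S$ be a
passive premouse satisfying $ZFC^-$, with largest cardinal $\nu$, whose proper
initial segments are mice. Suppose that $\eta=o(S)$ has uncountable
cofinality. There are a club $I\subset\eta$ and sets $C_\alpha\in S$, for
$\alpha\in I$, with the following properties.}
\begin{itemize}
\item[(a)] {\it $C_\alpha$ is a closed subset of $I\cap\alpha$ of order type
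$\leq\nu$, unbounded if $cf(\alpha)>\omega$, and $C_\beta=C_\alpha\cap\beta$
for $\beta\in C_\alpha$.}
\item[(b)] {\it Suppose that $D$ is a thread, i.e., an unbounded subset of $I$
with $D\cap\alpha=C_\alpha$ for all $\alpha\in D$, and that $D$ has order type
$\nu$. Then there is a collapsing mouse $N$ at $\nu$ with $N\|\eta=S$.}
\end{itemize}

The sequence is the canonical one of \cite{SZ}; see \cite{Fuchs} for the
change of indexing. Our premice have no superstrong extenders, so the
exception for subcompact cardinals does not arise. The mouse in (b) comes from
the direct limit of the collapsing structures attached to the points of $D$.
In \cite{threads} and \cite{JSSS} this limit is formed with $\nu$ regular in
$V$. For (b) only $cf(\eta)>\omega$ matters: every countable subset of the
limit lies in the range of a single limit map, which gives well-foundedness
and iterability. Note that (b) allows $N$ to project strictly below $\nu$.

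To deal with such mice we need a variant of the universality of the standard
parameter.

\bigskip
{\sc Lemma 1.2.} {\it Let $N$ be an $n$-mouse, and let $\theta$ be a limit
cardinal of $N$ with $\rho_{n+1}(N)<\theta<\rho_n(N)$. Let $H$ be the
transitive collapse of $Hull^N_{n+1}(\theta\cup p_{n+1}(N))$, and let
$\tau=\theta^{+H}$. Then $H\|\tau=N\|\tau$, and either
${\cal P}(\theta)\cap N\subset H$, or $N|\tau$ is active and its top extender
has natural length $\theta$.}

\bigskip
{\it Proof.} By reflection we may assume that $N$ is countable, and fix a
strategy with the weak Dodd--Jensen property. Compare the phalanx
$(N,H,\theta)$ with $N$. All extenders used have length $>\theta$ and natural
length $\geq\theta$. The new subset of $\rho_{n+1}(N)$ defined over $N$ is
also defined over $H$. Hence the argument for universality (\cite{FSIT} \S 8,
\cite{outline} \S 5) gives a common last model $P$, which lies above $H$ on
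the phalanx side and is reached without drops on either side. The iteration
maps $i\colon H\to P$ and $j\colon N\to P$ preserve the $(n+1)$st standard
parameter, and $i\upharpoonright\theta=id$.

In particular $P\|\theta^{+P}=H\|\tau$. The length of an extender used on the
$N$-side is a cardinal of $P$, hence at least $\tau$. So $N\|\tau=H\|\tau$.
If $j\upharpoonright\theta=id$, then $N$, $P$ and $H$ have the same subsets
of $\theta$.

Otherwise the first extender $E$ on the branch from $N$ to $P$ has a critical
point $\kappa<\theta$. Every $x\in{\cal P}(\theta)\cap P$ equals
$i(x)\cap\theta$, and $i(x)\in Hull^P_{n+1}(\theta\cup p_{n+1}(P))$. This
hull is contained in the range of the factor map from
$Ult_n(N,E\upharpoonright\theta)$ to $P$. Thus
$${\cal P}(\theta)\cap P\subset Ult(N|\kappa^{+N},E\upharpoonright\theta).$$
If the natural length of $E$ exceeded $\theta$, the initial segment condition
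would give $E\upharpoonright\theta\in P$, and $P$ would contain a map from
$\theta$ onto its own power set of $\theta$. So the natural length of $E$ is
$\theta$, and its length is $\theta^{+P}=\tau$. Then $E$ is the first extender
used on the $N$-side, and so it is the top extender of $N|\tau$.

\hfill $\square$ (Lemma 1.2)

\bigskip
From now on we assume, toward a contradiction, that no $N_\xi$ with
$\xi<\lambda$ is non-domestic, and we let $W$ be as in Fact A.

\bigskip
{\sc Lemma 1.3.} {\it A passive premouse of height $\lambda$ whose proper
initial segments are mice has no largest cardinal.}

\bigskip
{\it Proof.} Such a premouse satisfies $ZFC^-$, as $\lambda$ is regular.
Suppose that $\mu$ is its largest cardinal. Take a tower such that $X_0$
contains $\mu$ and the sequence $(C_\alpha:\alpha\in I)$ of Fact D, and let
$\nu$ be given by Lemma 1.1. Then $\nu\in I$ and $\mu<\nu$. For $\alpha<\nu$
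the set $C_\nu\cap\alpha$ is empty, or $C_\alpha$, or $C_\beta\cup\{\beta\}$
for some $\beta<\alpha$. So $C_\nu$ violates $(*)$.

\hfill $\square$ (Lemma 1.3)

\bigskip
Thus $W\models ZFC$. Fix a tower with $W\in X_0$, and fix $\nu$ as in Lemma
1.1. Every $\theta\in\Gamma$ is a limit cardinal of $W$ with
$W|\theta\prec W$. Since $\alpha^{+W}<\lambda$, we have
$$W|\alpha^{+W}\subset X_{\alpha+1}\quad\mbox{for all }\alpha<\lambda.
\eqno(1)$$
Types will be taken relative to the sequence of $W$. If $\theta\in\Gamma$ and
$cf(\theta)>\omega$, then
$$tp_\theta(s)=tp(s)\quad\mbox{for all }s\colon\omega\to\theta.\eqno(2)$$
[Collapsing a countably closed hull of size $\delta$ shows that a true
$\Sigma_{1+}$ statement with parameters in $H_\lambda$ has witnesses in
$H_\lambda$. As $s\in X_\theta$, it has witnesses in
$X_\theta\cap H_\lambda\subset V_\theta$.] The same observation shows that
the function $tp\upharpoonright{}^\omega\lambda$ belongs to $X_0$.

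A {\it $\nu$-structure} is an amenable expansion $M$ of a passive premouse
such that $M\|\nu=W|\nu$ and every bounded subset of $\nu$ in $M$ belongs to
$W$. For $d<o(M)$ let $M_d$ be the $d$th level of its $S$-hierarchy. We call
$M$ {\it short} if there is an increasing sequence of length $<\nu$, cofinal
in $o(M)$, all of whose proper initial segments belong to $M$. This is
automatic if $cf(o(M))=\omega$. On the other hand, $(*)$ and (1) show that a
$\nu$-structure of height $\nu$ is never short.

\bigskip
{\sc Lemma 1.4.} {\it Let $M$ be a $\nu$-structure. If some bounded subset of
$\nu$ is $\Sigma_1$ definable over $M$ from parameters and is not in $M$, then
$M$ is short. In particular $o(M)>\nu$.}

\bigskip
{\it Proof.} Let $b\subset\rho<\nu$ be such a set, and let $b^d$ consist of
those elements of $b$ whose membership has a witness in $M_d$. As
$b\notin M$, the set $D=\{d:b^{d+1}\not=b^d\}$ is cofinal in $o(M)$. On each
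proper initial segment of $D$, the map $d\mapsto\min(b^{d+1}\setminus b^d)$
is an injection into $\rho$ which belongs to $M$. The induced well-ordering
lies in $W|\nu$. So this initial segment has order type $<\rho^{+W}$, and its
enumeration is in $M$. Finally, $D$ has order type at most $\rho^{+W}<\nu$.

\hfill $\square$ (Lemma 1.4)

\bigskip
Here is our substitute for countably closed hulls. Let $M$ be a
$\nu$-structure of height $>\nu$, and let $\theta\in\Gamma\cap\nu$ have
uncountable cofinality. We say that $Z\prec_{\Sigma_1}M$ {\it reflects to
$\theta$} if $\theta\cup\{\nu\}\subset Z$ and, whenever
$B_k\in Z\cap{\cal P}(\nu)$ for $k<\omega$ and $Y\in X_\theta$,
$$Y\cap\prod_{k<\omega}B_k\not=\emptyset\quad\Longrightarrow\quad
Y\cap\prod_{k<\omega}(B_k\cap\theta)\not=\emptyset.$$
Taking the $B_k$ to be singletons, we see that then $Z\cap\nu=\theta$. The
next lemma is the main one.

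\bigskip
{\sc Lemma 1.5.} {\it Let $M$ be a short $\nu$-structure, and let $p\in M$.
There is a club $C\subset\Gamma\cap\nu$ such that for every $\theta\in C$ of
uncountable cofinality, the $\Sigma_1$ hull of $\theta\cup\{\nu,p\}$ in $M$
reflects to $\theta$.}

\bigskip
{\it Proof.} Let $h$ be a partial function on $\nu$, $\Sigma_1$ over $M$ in
$\nu$ and $p$, such that $h''\theta$ is the hull in question for all
$\theta\leq\nu$ in $\Gamma$. Write $h(\xi)=y$ as $\exists z\,\psi(\xi,y,z)$,
where $\psi$ is $\Sigma_0$. For $d<o(M)$ put
$$A^d=\{(\xi,\zeta)\in\nu\times\nu:\exists y,z\in M_d\,
(\psi(\xi,y,z)\wedge\zeta\in y)\}.$$
Then $A^d\in M$. If $h(\xi)\subset\nu$, then $h(\xi)$ is the section
$(A^d)_\xi$ for all sufficiently large $d$.

There are $\gamma<\nu$ and sets $A_j\subset\nu\times\nu$, $j<\gamma$, such
that
\begin{itemize}
\item[(i)] $(A_j\cap(\alpha\times\alpha):j\leq i)\in X_{\alpha+1}$ whenever
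$i<\gamma\leq\alpha<\nu$, and
\item[(ii)] for $\theta\in\Gamma\cap\nu$, any countably many subsets of $\nu$
from $h''\theta$ are sections of a single $A_j$, with indices below $\theta$.
\end{itemize}
If $cf(o(M))>\omega$, let $(d_j:j<\gamma)$ witness shortness and set
$A_j=A^{d_j}$. The sequence in (i) belongs to $M$, hence to $W|\alpha^{+W}$,
and (1) applies. If $cf(o(M))=\omega$, let $(d_m:m<\omega)$ be cofinal in
$o(M)$, and set $\gamma=1$ and
$$A_0=\{(\omega\xi+m,\zeta):(\xi,\zeta)\in A^{d_m}\}.$$
Now (i) follows from (1) and the countable closure of $X_{\alpha+1}$. In both
cases (ii) is clear.

Fix $\beta$ with $\gamma\leq\beta<\nu$. Let $(Y_k:k<\delta)\in X_{\beta+1}$
list the subsets of ${}^\omega(\lambda\times\lambda)$ which lie in $X_\beta$.
For $(j,k)\in\gamma\times\delta$ let $f(j,k)$ be the least $\alpha$ such that
$Y_k$ meets ${}^\omega(A_j\cap(\alpha\times\alpha))$, and let $f(j,k)=0$ if
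there is none. Since $cf(\nu)>\omega$, the values of $f$ are below $\nu$.

We claim that $f$ is bounded in $\nu$. Suppose not. Order
$\gamma\times\delta$ lexicographically, and consider the set of record values
$$a=\{f(u):f(v)<f(u)\mbox{ for all }v<u\}.$$
Its order type is at most $\delta\cdot\gamma<\nu$. Given $\alpha$ with
$\beta\leq\alpha<\nu$, let $u=(i,k)$ be least such that $f(u)\geq\alpha$.
Then $f(u)\in a$, so $a$ is unbounded in $\nu$. Moreover, $a\cap\alpha$ is the
set of record values attained before $u$. All values attained before $u$ are
less than $\alpha$, so they can be computed from $u$, the list of the $Y_k$,
and $(A_j\cap(\alpha\times\alpha):j\leq i)$. By (i),
$a\cap\alpha\in X_{\alpha+1}$. This contradicts $(*)$.

Let $b(\beta)<\nu$ bound $f$, and let $C$ be the set of
$\theta\in\Gamma\cap\nu$ above $\gamma$ which are closed under $b$. For
$\theta\in C$, each element of $X_\theta$ which meets ${}^\omega A_j$ also
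meets ${}^\omega(A_j\cap(\theta\times\theta))$.

Finally, let $\theta\in C$ have uncountable cofinality, let
$B_k\in h''\theta$ be subsets of $\nu$, and let $Y\in X_\theta$ meet
$\prod_kB_k$. By (ii), $B_k=(A_j)_{\xi_k}$ for one $j$ and some
$\xi_k<\theta$. As $X_\theta$ is countably closed, it contains
$$Y'=\{((\xi_k,s(k)):k<\omega):s\in Y\cap{}^\omega\lambda\}.$$
This set meets ${}^\omega A_j$, hence it meets
${}^\omega(A_j\cap(\theta\times\theta))$. So $Y$ meets
$\prod_k(B_k\cap\theta)$.

\hfill $\square$ (Lemma 1.5)

\bigskip
Since $cf(\nu)\geq\aleph_2$, every club in $\nu$ has arbitrarily large points
of uncountable cofinality. When $Z\prec_{\Sigma_1}M$ reflects to $\theta$, we
write $\pi\colon\bar M\to M$ for the inverse of the transitive collapse of
$Z$, and $F$ for the $(\theta,\nu)$-extender derived from $\pi$. Note that
$\pi(W|\theta)=W|\nu$.

\bigskip
{\sc Lemma 1.6.} {\it If $Z$ reflects to $\theta$, then $F$ is certified, and
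${\cal P}(\theta)\cap\bar M$ is a proper subset of ${\cal P}(\theta)\cap W$.}

\bigskip
{\it Proof.} We identify finite sets of ordinals with their G\"odel codes.
Let $s\colon\omega\to\nu$, and let ${\cal A}$ be a countable family of sets
measured by $F$. We may assume that $[\theta]^1\in{\cal A}$. List as
$(u_k,x_k)$, $k<\omega$, all pairs such that $u_k\subset\omega$ is finite,
$x_k\in{\cal A}$, and $s''u_k\in\pi(x_k)$. Every real is in $X_\theta$, so
$$Y=\{(t''u_k:k<\omega):t\in{}^\omega\lambda\wedge tp(t)=tp(s)\}\in X_\theta.$$
This set meets $\prod_k\pi(x_k)$, and therefore it meets $\prod_kx_k$. Let $t$
witness the latter. As $[\theta]^1\in{\cal A}$, the range of $t$ is contained
in $\theta$, and $tp_\theta(t)=tp(s)$ by (2). Hence $F$ is certified.

If $x\in{\cal P}(\theta)\cap\bar M$, then $x=\pi(x)\cap\theta\in W$. Suppose
that conversely ${\cal P}(\theta)\cap W\subset\bar M$. Then $F$ is an extender
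over $W$ with $i_F(W|\theta)=W|\nu$. By Fact B its proper initial segments
belong to $W$, and they witness that $\theta$ is a Shelah cardinal in
$W|\nu$. So $\theta$ is a limit of Woodin cardinals and of $<\theta$-strong
cardinals in $W$. By Fact B it is also the critical point of a total extender
on the sequence. This contradicts the domesticity of $W$.

\hfill $\square$ (Lemma 1.6)

\bigskip
A {\it $\nu$-mouse} is a sound collapsing mouse $Q$ at $\nu$ such that
$W|\nu\lhd Q$ and $\rho_\omega(Q)=\nu$. An example is $W|(\nu+\omega)$. Lemma
1.4 shows that once a projectum of a premouse extending $W|\nu$ equals $\nu$,
so do all later ones, because the corresponding reducts are $\nu$-structures
of height $\nu$. Therefore:
\begin{itemize}
\item[(3)] If $N$ is a collapsing mouse at $\nu$, $W|\nu\lhd N$, and
$\rho_k(N)=\nu$ for some $k$, then $N$ is a $\nu$-mouse.
\end{itemize}

The following lemma handles the one kind of level of $W$ which cannot be
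lifted by an ordinary fine structural ultrapower.

\bigskip
{\sc Lemma 1.7.} {\it Let $Z\prec_{\Sigma_1}M$ reflect to $\theta$, and let
$\tau=\theta^{+\bar M}$. Suppose that $\bar M\|\tau=W\|\tau$ and that $W|\tau$
has a top extender $E$ of natural length $\theta$. Then some $\nu$-mouse
properly extends every $\nu$-mouse $Q\lhd M$ which belongs to $Z$.}

\bigskip
{\it Proof.} Let $\mu$ be the critical point of $E$, and let
$U=Ult(W|\mu^{+W},E)$. Then $U\|\theta^{+U}=W\|\tau$, so we may form
$U^*=Ult(U,F)$. It is well-founded, as $F$ is countably complete. The maps
$i_F$ and $\pi$ agree on the subsets of $\theta$ in $U$. Hence
$U^*|\nu=W|\nu$. Also, each $Q$ as in the statement is an initial segment of
$U^*$, since $\pi^{-1}(Q)$ is coded by a subset of $\theta$.

Let $G$ be the $(\mu,\nu)$-extender derived from $i_F\circ i_E$. The
generators of $E$ lie below $\theta$, so $U^*=Ult(W|\mu^{+W},G)$.

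We check that $G$ is certified. The level $W|\tau$ is the core of some
$N_\xi$. The core map is the identity below $\theta$, since $\theta$ is a
cardinal of $W$. So $E\upharpoonright\theta$ is certified. Let
$s\colon\omega\to\nu$ and a countable family ${\cal A}$ be given. Apply the
certification of $F$ to $s$ and the sets $i_E(x)\cap[\theta]^{<\omega}$,
$x\in{\cal A}$. The resulting $s'\colon\omega\to\theta$ has $tp(s')=tp(s)$,
by (2). Now the certification of $E\upharpoonright\theta$, applied to $s'$ and
${\cal A}$, gives the required $\bar s\colon\omega\to\mu$.

Thus Fact B applies to $G$. The generators of $G$ are unbounded in $\nu$,
since otherwise some $G\upharpoonright\xi\in W$ would collapse $\nu$ in $W$.
It follows that $U^*\|\nu^{+U^*}$, with the trivial completion of $G$ on top,
is a type III premouse $N$ with $\rho_0(N)=\nu$. A countable elementary
substructure of its squash has some supremum $\xi<\nu$. It embeds cofinally
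into $(W|\xi,G\upharpoonright\xi)$, which is the squash of a level of $W$. So
$N$ is a mouse, and by (3) it is a $\nu$-mouse.

\hfill $\square$ (Lemma 1.7)

\bigskip
{\sc Lemma 1.8.} {\it Let $N$ be a collapsing mouse at $\nu$ with
$W|\nu\lhd N$. Then some $\nu$-mouse properly extends every $\nu$-mouse
$Q\lhd N$.}

\bigskip
{\it Proof.} Let $n$ witness that $N$ is a collapsing mouse. By (3) we may
assume that $\rho_{n+1}(N)<\nu<\rho_n(N)$. The $n$th reduct $M$ of $N$ is
short, by Lemma 1.4. Apply Lemma 1.5 with $p=p_{n+1}(N)$, obtaining a hull $Z$
which reflects to some $\theta>\rho_{n+1}(N)$. We take $\theta$ so large that
$\nu$ is in the hull of $\theta\cup p$. Then $\bar M$ is the reduct of the
premouse $H$ of Lemma 1.2. By Lemma 1.6 the first alternative of Lemma 1.2
fails. So the hypotheses of Lemma 1.7 hold.

It remains to see that every $\nu$-mouse $Q\lhd N$ is an initial segment of a
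$\nu$-mouse $Q'\lhd M$ in $Z$. The hull $Z$ is cofinal in $o(M)$, as otherwise
the new subset of $\rho_{n+1}(N)$ would be in $M$. Let $B\subset\nu$ be
definable over $Q$ with $B\notin Q$. In the notation of Lemma 1.5 we have
$M=h''\nu$, so $B$ is a section of $A^d$ for some $d\in Z$. Let $Q'$ be the
first level of $N$ over which $A^d$ is definable. Then $Q'$ is as required.

\hfill $\square$ (Lemma 1.8)

\bigskip
{\it Proof} of the Theorem. We continue to assume that no $N_\xi$ with
$\xi<\lambda$ is non-domestic. Let ${\cal S}$ be a maximal $\lhd$-chain of
$\nu$-mice. For $Q\in{\cal S}$ let $J(Q)$ be the passive premouse of height
$o(Q)+\omega$ extending $Q$. Let $S$ be the union of these premice, and put
$\eta=o(S)$. Then $S$ is a $\nu$-structure. Each $\nu$-mouse has size
$\delta$, so $\eta\leq\lambda$, and in fact $\eta<\lambda$ by Lemma 1.3. By
maximality,
\begin{itemize}
\item[(4)] no $\nu$-mouse properly extends every member of ${\cal S}$.
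\end{itemize}

{\sc Claim.} There are a $\nu$-structure $M$ expanding $S$ and some
$Z\prec_{\Sigma_1}M$ such that $Z$ reflects to some $\theta$ and
$Z\cap{\cal S}$ is cofinal in ${\cal S}$.

\bigskip
{\it Proof.} Suppose first that $cf(\eta)=\omega$. Let $D\subset\eta$ be
cofinal of order type $\omega$. Apply Lemma 1.5 to $M=(S,D)$, where $p$ is the
last member of ${\cal S}$ if there is one. The resulting hulls contain $p$ and
all points of $D$, so they are as desired.

Suppose next that $\omega<cf(\eta)<\delta$. Let ${\cal D}\subset{\cal S}$ be
cofinal of order type $cf(\eta)$. For $Q\in{\cal D}$ let $Z^Q_\theta$ be the
$\Sigma_1$ hull of $\theta\cup\{\nu,Q\}$ in the short $\nu$-structure $J(Q)$.
If $Q\lhd Q'$ are in ${\cal D}$, then $Q\in Z^{Q'}_\theta$ for all
sufficiently large $\theta<\nu$, by the soundness of $Q'$. As
$cf(\nu)=\delta$, we may intersect the clubs given by Lemma 1.5 and find one
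$\theta$ such that all the $Z^Q_\theta$ reflect to $\theta$ and form an
increasing chain. Their union $Z$ is a cofinal $\Sigma_0$ elementary
substructure of $S$, hence $\Sigma_1$ elementary. Each countable subset of $Z$
is contained in one $Z^Q_\theta$. So $Z$ reflects to $\theta$.

Suppose finally that $cf(\eta)=\delta$. Then $\nu$ is the largest cardinal of
$S$. Let us first show that $S\models ZFC^-$. If not, there is $n$ with
$\rho_{n+1}(S)\leq\nu$ and $\rho_n(S)=\eta$. The hull
$Hull^S_{n+1}(\nu\cup p_{n+1}(S))$ is cofinal in $\eta$, so it contains
cofinally many $\nu$-mice, and hence it is all of $S$. A countable elementary
substructure of $S$ embeds cofinally and $\Sigma_n$ elementarily into
$S\|\alpha$, where $\alpha<\eta$ is its supremum. So $S$ is an $n$-mouse, and
thus a collapsing mouse at $\nu$. Lemma 1.8 now contradicts (4).

Therefore Fact D applies to $S$. Since $cf(\eta)=\delta$ and $\square(\delta)$
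fails, its sequence has a thread $D$. [Pull the sequence back along a
continuous cofinal map from $\delta$ into $I$. The pullback can be bounded at
a limit ordinal only if that ordinal has countable cofinality, and there we
append a cofinal $\omega$-sequence. A thread through the resulting coherent
sequence on $\delta$ induces $D$.] The order type of $D$ is at most $\nu$. It
cannot be $\nu$, by Fact D(b), Lemma 1.8 and (4). So $M=(S,D)$ is a short
$\nu$-structure. Apply Lemma 1.5 to $M$, taking $\theta$ above the order type
of $D$. The resulting hull contains all points of $D$.

\hfill $\square$ (Claim)

\bigskip
Let $Z$ and $\theta$ be as in the Claim, with the associated
$\pi\colon\bar M\to M$ and $F$. For $Q\in Z\cap{\cal S}$, the map $\pi$ embeds
$\bar Q=\pi^{-1}(Q)$ elementarily into $Q$, with critical point
$\theta=\rho_\omega(\bar Q)$. By Fact C, $\bar Q\lhd W$. The premouse
underlying $\bar M$ is the union of the $J(\bar Q)$, so it equals $W\|\tau$
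for some $\tau$. By Lemma 1.6, $\tau<\theta^{+W}$.

Let $R$ be the first level of $W$ of height $\geq\tau$ with
$\rho_\omega(R)=\theta$. Then $R$ and $\bar M$ have the same subsets of
$\theta$. If $\rho_0(R)=\theta$, then $R=W|\tau$ has a top extender of natural
length $\theta$, and Lemma 1.7 contradicts (4). So there is $n$ with
$\rho_{n+1}(R)=\theta<\rho_n(R)$, and we may form
$$i\colon R\to N=Ult_n(R,F).$$

By Lemma 1.6, $F$ is countably complete. Hence countable substructures of $N$
can be mapped back into $R$, so that $N$ is well-founded and is an $n$-mouse.
The maps $i$ and $\pi$ agree on the subsets of $\theta$ in $R$. Thus
$\nu=i(\theta)$ is a cardinal of $N$, $W|\nu\lhd N$, and $Q=i(\bar Q)\lhd N$
for all $Q\in Z\cap{\cal S}$. So $N$ properly extends every member of
${\cal S}$.

Let $q=i(p_{n+1}(R))$. As $R$ is sound, $N=Hull^N_{n+1}(\nu\cup q)$, and so
$\rho_{n+1}(N)\leq\nu<\rho_n(N)$. The images of the solidity witnesses of $R$
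show that $q$ is solid, whence $q=p_{n+1}(N)\setminus\nu$. Therefore $N$ is a
collapsing mouse at $\nu$, and Lemma 1.8 contradicts (4).

This contradiction shows that the construction reaches a non-domestic
premouse. Let $N_\xi$ be the first one. Its top extender witnesses that it is
non-domestic. If $\kappa$ is the critical point, then $N_\xi|\kappa$ is a
model of $ZFC$ with a proper class of Woodin cardinals and a proper class of
strong cardinals. The top extender is countably complete, so it can be
iterated linearly through the ordinals. The union of the images of
$N_\xi|\kappa$ is the desired inner model. Finally, $N_\xi|\kappa$ has a
cardinal which is a limit of Woodin cardinals and of strong cardinals. By a
theorem of Woodin (cf.\ \cite{DM}), the derived model at such a cardinal
satisfies $AD_{\mathbb R}$.

\hfill $\square$ (Theorem)

\begin{thebibliography}{99}
\bibitem{Abr} Abraham, U., {\it Aronszajn trees on $\aleph_2$ and $\aleph_3$},
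Ann. Pure Appl. Logic {\bf 24} (1983), pp. 213--230.
\bibitem{ANS} Andretta, A., Neeman, I., and Steel, J., {\it The domestic
levels of $K^c$ are iterable}, Israel J. Math. {\bf 125} (2001), pp. 157--201.
\bibitem{BLS} Blue, D., Larson, P., and Sargsyan, G., {\it The failure of
square at all uncountable cardinals is weaker than a Woodin limit of Woodin
cardinals}, arXiv:2602.13077.
\bibitem{Pmax} Caicedo, A., Larson, P., Sargsyan, G., Schindler, R., Steel,
J., and Zeman, M., {\it Square principles in ${\mathbb P}_{\max}$ extensions},
arXiv:1205.4275.
\bibitem{FMS} Foreman, M., Magidor, M., and Schindler, R., {\it The
consistency strength of successive cardinals with the tree property}, J.
Symb. Logic {\bf 66} (2001), pp. 1837--1847.
\bibitem{Fuchs} Fuchs, G., {\it $\lambda$-structures and $s$-structures:
translating the models}, and {\it $\lambda$-structures and $s$-structures:
translating the iteration strategies}, Ann. Pure Appl. Logic {\bf 162} (2011).
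\bibitem{fine} Jensen, R., {\it The fine structure of the constructible
hierarchy}, Ann. Math. Logic {\bf 4} (1972), pp. 229--308.
\bibitem{JSSS} Jensen, R., Schimmerling, E., Schindler, R., and Steel, J.,
{\it Stacking mice}, J. Symb. Logic {\bf 74} (2009), pp. 315--335.
\bibitem{MiSch} Mitchell, W., and Schindler, R., {\it A universal extender
model without large cardinals in $V$}, J. Symb. Logic {\bf 69} (2004), pp.
371--386.
\bibitem{FSIT} Mitchell, W., and Steel, J., {\it Fine structure and iteration
trees}, Lecture Notes in Logic {\bf 3}, Springer, 1994.
\bibitem{threads} Schimmerling, E., {\it Coherent sequences and threads},
Adv. Math. {\bf 216} (2007), pp. 89--117.
\bibitem{SZ} Schimmerling, E., and Zeman, M., {\it Characterization of
$\square_\kappa$ in core models}, J. Math. Logic {\bf 4} (2004), pp. 1--72.
\bibitem{WCTP} Schindler, R., {\it Weak covering and the tree property},
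Arch. Math. Logic {\bf 38} (1999), pp. 515--520.
\bibitem{Sh} Shelah, S., {\it Reflecting stationary sets and successors of
singular cardinals}, Arch. Math. Logic {\bf 31} (1991), pp. 25--53.
\bibitem{CMIP} Steel, J., {\it The core model iterability problem}, Lecture
Notes in Logic {\bf 8}, Springer, 1996.
\bibitem{DM} Steel, J., {\it The derived model theorem}, in: Logic Colloquium
2006, Cambridge University Press, 2009.
\bibitem{outline} Steel, J., {\it An outline of inner model theory}, in:
Handbook of Set Theory, Springer, 2010.
\bibitem{Tod} Todor\v cevi\'c, S., {\it Partitioning pairs of countable
ordinals}, Acta Math. {\bf 159} (1987), pp. 261--294.
\bibitem{Trang} Trang, N., {\it New lower bound consistency results for
fragments of Martin's Maximum}, preprint, 2025.
\end{thebibliography}
\end{document}
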